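\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}


\begin{document}

\title[Good-$\lambda$ inequalities in several parameters]
{The good-$\lambda$ inequality for multiparameter dyadic martingales:
critical threshold and sharp decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the good-$\lambda$ inequality of Burkholder--Gundy and
Chang--Wilson--Wolff for dyadic martingales with any number $d$ of parameters.
If $K>2^d-1$, the measure of the set $\{f^*>K\lambda,\ Sf\le\eps\lambda\}$ is at
most $C\exp(-c\eps^{-2/d})$ times that of $\{f^*>\lambda\}$. This holds for
Hilbert space valued functions and with product Muckenhoupt weights. The exponent
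$2/d$ is optimal, and for $K<2^d-1$ there is no decay at all. In particular, the
inequality with the customary constant $K=2$ is false when $d\ge2$. The main tool
is a new covering lemma for product spaces.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\ge1$. For $j\ge0$, let $E^i_j$ be the operator that averages a function on
$[0,1)^d$, in the $i$-th variable, over the dyadic intervals of length $2^{-j}$.
Put $E^i_{-1}=0$ and $\Delta^i_j=E^i_j-E^i_{j-1}$. For $\bj=(j_1,\dots,j_d)$ write
\[
E_\bj=E^1_{j_1}\cdots E^d_{j_d},\qquad
\Delta_\bj=\Delta^1_{j_1}\cdots\Delta^d_{j_d}.
\]
If $f$ is integrable, with values in a real Hilbert space $H$, the martingale
$E_\bj f$ consists of rectangular partial sums of the multiple Haar series of $f$.
Its maximal function and its square function are
\[
f^*=\sup_{\bj\ge0}|E_\bj f|,\qquad
Sf=\Big(\sum_{\bj\ge0}|\Delta_\bj f|^2\Big)^{1/2}.
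\]
Given $K,\eps>0$, we denote by $\Gamma_d(K,\eps)$ the least constant such that
\begin{equation}\label{eq:gamma}
|\{f^*>K\lambda,\ Sf\le\eps\lambda\}|\le\Gamma_d(K,\eps)\,|\{f^*>\lambda\}|
\end{equation}
for all real valued $f$ and all $\lambda>0$. A good-$\lambda$ inequality is the
assertion that $\Gamma_d(K,\eps)\to0$ as $\eps\to0$, with $K$ fixed.

For $d=1$, inequalities of this kind go back to D.~L.~Burkholder and R.~F.~Gundy
\cite{BG}. S.-Y.~A.~Chang, J.~M.~Wilson and T.~Wolff \cite{CWW} found the sharp
form $\Gamma_1(2,\eps)\le C\exp(-c\eps^{-2})$. These proofs stop the martingale
the first time it exceeds $\lambda$. With two or more parameters there is no such
first time, and the theory has been built on substitutes. The $L^p$ comparison of
$f^*$ and $Sf$ for two parameters is due to J.~Brossard \cite{Br}. In the
polydisc, the work of R.~F.~Gundy and E.~M.~Stein \cite{GS} and of K.~Merryfield
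\cite{Me} rests on distribution inequalities which have an additional integral
term and no small factor. J.~Pipher \cite{Pi1,Pi2} extended the exponential
integrability theorem of \cite{CWW} to two parameters and to vector valued
martingales, and R.~Fefferman and J.~Pipher \cite{FP} used the iteration of vector
valued estimates to obtain sharp weighted bounds. To our knowledge, it has
remained open whether the good-$\lambda$ inequality itself holds for any $d\ge2$
and any $K$.

We answer this question for every $d$. The answer depends on $K$.

\begin{Theo}\label{th:main}
Let $d\ge1$ and $K>0$. Then
\[
\lim_{\eps\to0}\Gamma_d(K,\eps)=0\quad\text{if }K>2^d-1,\qquad
\lim_{\eps\to0}\Gamma_d(K,\eps)>0\quad\text{if }K<2^d-1 .
\]
\end{Theo}

The positive half follows from a quantitative estimate with weights. For
$1<p<\infty$, a positive function $\omega$ on $[0,1)^d$ is a product dyadic $A_p$
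weight if
\[
[\omega]_p=\sup_R\Big(\frac1{|R|}\int_R\omega\Big)
\Big(\frac1{|R|}\int_R\omega^{-1/(p-1)}\Big)^{p-1}<\infty,
\]
where $R$ runs over all products of dyadic intervals. We write
$d\mu=\omega\,dx$.

\begin{Theo}\label{th:weighted}
Let $\omega$ be a product dyadic $A_p$ weight, let $\kappa>0$, and put
$K=2^d-1+\kappa$. Then, for every integrable $f\colon[0,1)^d\to H$ and all
$\eps,\lambda>0$,
\[
\mu(\{f^*>K\lambda,\ Sf\le\eps\lambda\})\le
C\exp\big(-c(\kappa/\eps)^{2/d}\big)\,\mu(\{f^*>\lambda\}),
\]
where $C$ and $c>0$ depend only on $d$, $p$ and $[\omega]_p$.
\end{Theo}

We record two consequences. The first is a product martingale analogue of the
ratio inequalities of \cite{FGSS,MU}. The second extends the martingale estimate
behind the work of L.~Grafakos, P.~Honz\'{\i}k and A.~Seeger \cite{GHS} on maximal
multipliers; see \cite{Ho} for maximal multipliers of product type.

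\begin{Cor}\label{cor}
Let $\omega$ be as above and let $0<q<\infty$. Then
\begin{equation}\label{eq:ratio}
\int_{\{Sf>0\}}(f^*)^q\exp\big(c\,(f^*/Sf)^{2/d}\big)\,d\mu
\le C_q\int(f^*)^q\,d\mu,
\end{equation}
with $c>0$ independent of $q$. Moreover, for $N\ge2$,
\begin{equation}\label{eq:many}
\Big\|\max_{1\le\nu\le N}f_\nu^*\Big\|_{L^q(\mu)}\le
C_q(\log N)^{d/2}\Big\|\max_{1\le\nu\le N}Sf_\nu\Big\|_{L^q(\mu)}.
\end{equation}
\end{Cor}

The negative half of Theorem \ref{th:main}, and the sharpness of Theorem
\ref{th:weighted}, are contained in the next two results.

\begin{Theo}\label{th:threshold}
Let $0<\eps\le1$. Then $\Gamma_d(K,\eps)\ge c(d,K)>0$ if $0<K<2^d-1$, and
$\Gamma_d(2^d-1,\eps)\ge c(d)\,\eps^d$.
\end{Theo}

\begin{Theo}\label{th:decay}
Let $K\ge1$ and $0<\eps\le1$. Then
$\Gamma_d(K,\eps)\ge\exp(-C(d,K)\,\eps^{-2/d})$.
\end{Theo}

Thus decay of the form $\exp(-c\eps^{-2/d})$ holds exactly when $K>2^d-1$. We do
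not decide whether a slower decay holds at $K=2^d-1$, and we do not treat the
inequality with $f^*$ and $Sf$ interchanged.

A covering lemma takes the place of the stopping time. By a \emph{segment} in the
direction $i$ we mean a set obtained from a point by letting its $i$-th coordinate
run over a dyadic interval. Let $\Omega\subset[0,1)^d$ be a finite union of dyadic
cubes. Each $z\in\Omega$ lies on a maximal segment in the direction $i$ contained
in $\Omega$, and we call $I_i(z)$ the corresponding dyadic interval. Let
$\widehat I$ be the dyadic parent of $I$, with $\widehat I=I$ when $I=[0,1)$, and
put
\[
\widehat R(z)=\widehat{I_1(z)}\times\dots\times\widehat{I_d(z)}.
\]
This rectangle may be far larger than $\Omega$, as happens at the centre of a thin
cross. The lemma says that such points are rare.

\begin{Lem}\label{lem:cover}
Let $\omega$ be a product dyadic $A_p$ weight and let $0<\eta<1$. There are sets
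$Z\subset\Omega$ and $U\subset[0,1)^d$ such that
\[
\mu(Z)\le\eta\,\mu(\Omega),\qquad \mu(U)\le C\eta^{-\alpha}\mu(\Omega),\qquad
\widehat R(z)\subset U\quad\text{for all }z\in\Omega\setminus Z.
\]
The constants $C$ and $\alpha>0$ depend only on $d$, $p$ and $[\omega]_p$.
\end{Lem}

Journ\'e's lemma \cite{Jo} concerns rectangles contained in $\Omega$. Here we only
know that $d$ segments through one point are contained in $\Omega$. Our proof runs
a random walk along the maximal segments and then reverses it, which allows the
lengths of the segments to be compared in one direction at a time.

In Section \ref{sec:weighted} we prove an exponential estimate and combine it with
Lemma \ref{lem:cover} to obtain Theorem \ref{th:weighted}. Corollary \ref{cor} is
deduced in Section \ref{sec:cor}. Section \ref{sec:negative} contains the examples
for Theorems \ref{th:threshold} and \ref{th:decay}. Lemma \ref{lem:cover} is
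proved in Section \ref{sec:cover}.

The letters $C$ and $c$ denote positive constants which, unless otherwise
indicated, depend only on $d$, $p$ and $[\omega]_p$. Inequalities between
multi-indices are understood coordinatewise. The average of $g$ over a segment
$\ell$, with respect to length, is written $\langle g\rangle_\ell$.

\section{An exponential estimate. Proof of Theorem \ref{th:weighted}}
\label{sec:weighted}

We begin with a reduction. The functions $f_n=E_{(n,\dots,n)}f$ satisfy
$f_n^*\uparrow f^*$ and $Sf_n\le Sf$. It is therefore enough to prove Theorem
\ref{th:weighted} for \emph{step functions}, that is, functions constant on the
dyadic cubes of a fixed side $2^{-n}$. Replacing $\omega$ by
$E_{(n,\dots,n)}\omega$ does not change the measure of these cubes, and by
Jensen's inequality it does not increase $[\omega]_p$. So we may assume, here and
in Lemma \ref{lem:cover}, that $\omega$ is a step function too.

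The restriction of $\omega$ to any line parallel to an axis is then a
one-dimensional dyadic $A_p$ weight with constant at most $[\omega]_p$. Let
$M_ig=\sup_jE^i_j|g|$. By the dyadic forms of Muckenhoupt's theorem and of the
reverse H\"older inequality (see \cite[Ch.~7]{Du}), there are $C_0\ge1$ and
$r\ge1$, depending only on $p$ and $[\omega]_p$, such that
\begin{equation}\label{eq:W1}
\|M_ig\|_{L^p(\mu)}\le C_0\|g\|_{L^p(\mu)},\qquad i=1,\dots,d,
\end{equation}
and, for every segment $\ell$ and every $g\ge0$,
\begin{equation}\label{eq:W2}
\frac{\langle g\omega\rangle_\ell}{\langle\omega\rangle_\ell}
\le C_0\langle g^r\rangle_\ell^{1/r}.
\end{equation}

\subsection{Two lemmas}

The first lemma is the known Hilbert space form of the estimate of \cite{CWW}; see
\cite{Pi2,Pin}. We include its short proof.

\begin{Lem}\label{lem:one}
Let $I$ be a dyadic interval of length $2^{-\rho}$, let $g\colon I\to H$ be a step
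function, and let $t,b>0$. The set of points of $I$ at which
\[
\sup_{j\ge\rho}|E_jg-E_\rho g|>tb\qquad\text{and}\qquad
\sum_{j>\rho}|\Delta_jg|^2\le b^2
\]
has length at most $2e^{-t^2/2}|I|$. If $\omega$ is a weight on $[0,1)$ satisfying
\eqref{eq:W2}, this set has $\mu$-measure at most $2C_0e^{-t^2/(2r)}\mu(I)$.
\end{Lem}

\begin{proof}
The function $s\mapsto\cosh\sqrt s$ is convex. Hence, for $u,v\in H$ of given
norms, $\cosh|u+v|+\cosh|u-v|$ is largest when $u$ and $v$ are parallel, and so
\[
\tfrac12\big(\cosh|u+v|+\cosh|u-v|\big)\le\cosh|u|\cosh|v|
\le e^{|v|^2/2}\cosh|u|.
\]
On each dyadic interval of length $2^{-(j-1)}$, with $j>\rho$, the function
$\Delta_jg$ takes two opposite values. It follows that
\[
Y_j=\cosh\Big(\frac tb\,|E_jg-E_\rho g|\Big)
\exp\Big(-\frac{t^2}{2b^2}\sum_{\rho<k\le j}|\Delta_kg|^2\Big),\qquad j\ge\rho,
\]
is a positive supermartingale on $I$ with $Y_\rho=1$. On the set in question,
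$\sup_jY_j\ge\frac12e^{t^2/2}$. The maximal inequality for supermartingales gives
the first assertion. The second follows by applying \eqref{eq:W2} to the indicator
of the set.
\end{proof}

The next lemma is proved by iterating vector valued estimates, as in
\cite{Pi1,FP}, with one further stopping argument. It requires the square function
to be small only at the point under consideration. Put $A_d=2\cdot3^{d-1}$.

\begin{Lem}\label{lem:exp}
Let $\omega$ be a positive step function satisfying \eqref{eq:W2}, let $f$ be a
step function with values in a Hilbert space, and let $t\ge1$, $b>0$. Then
\[
\mu(\{f^*>A_dt^db,\ Sf\le b\})\le C(d,C_0)\,e^{-t^2/(2r)}\mu(\{Sf>0\}).
\]
\end{Lem}

\begin{proof}
Call a set \emph{negligible} if its measure is at most
$C(d,C_0)e^{-t^2/(2r)}\mu(\{Sf>0\})$.

Let $d=1$. Consider the maximal dyadic intervals $I$ such that
$\Delta_{\rho+1}f\ne0$ on $I$, where $|I|=2^{-\rho}$. They are disjoint and
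contained in $\{Sf>0\}$. Outside them, $f^*=|E_0f|\le Sf$. On such an $I$ we have
$E_jf=E_0f$ for $0\le j\le\rho$. Thus $f^*>2tb$ and $Sf\le b$ imply
$\sup_{j\ge\rho}|E_jf-E_\rho f|>tb$, and we conclude by Lemma \ref{lem:one}.

Let $d\ge2$, and assume the lemma in lower dimensions for all Hilbert spaces.
Write the points as $(x,y)\in[0,1)\times[0,1)^{d-1}$, mark with $x$ or $y$ the
operators acting in these variables, and put $A=A_{d-1}$. Property \eqref{eq:W2}
passes to the slices $\omega(x,\cdot)$ and $\omega(\cdot,y)$. We apply the
induction hypothesis three times on slices, and integrate in the remaining
variable.

For fixed $x$, the function $y\mapsto(\Delta^x_jf(x,y))_j$ takes values in
$\ell^2(H)$, and its square function is $Sf$. So, on $\{Sf\le b\}$ and outside a
negligible set,
\begin{equation}\label{eq:a}
\sup_\bk\Big(\sum_j|\Delta^x_jE^y_\bk f|^2\Big)^{1/2}\le At^{d-1}b.
\end{equation}
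For fixed $y$, the function $x\mapsto(\Delta^y_\bk f(x,y))_\bk$ also has square
function $Sf$, and its norm is $S^yf$. By the case $d=1$, we have $S^yf\le2tb$ on
$\{Sf\le b\}$ outside a negligible set. Finally, apply the induction hypothesis to
$f(x,\cdot)$, with $2tb$ in place of $b$. Since $\{S^yf>0\}\subset\{Sf>0\}$, we
find that, on $\{Sf\le b\}$ and outside a negligible set,
\begin{equation}\label{eq:b}
\sup_\bk|E^y_\bk f|\le2At^db.
\end{equation}

It remains to show that the points satisfying \eqref{eq:a}, \eqref{eq:b} and
$f^*>3At^db$ form a negligible set. Fix $y$. The set $\{x:f^*(x,y)>3At^db\}$ is
the union of the maximal dyadic intervals $I$, say of length $2^{-\rho}$, on which
$|E^x_\rho E^y_\bk f(\cdot,y)|>3At^db$ for some $\bk$. These intervals are
disjoint, and $I\times\{y\}\subset\{Sf>0\}$. For each $I$ choose one such $\bk$
and put $g=E^y_\bk f(\cdot,y)$. At a point of $I$ where \eqref{eq:a} and
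\eqref{eq:b} hold,
\[
|g-E_\rho g|>At^db,\qquad\sum_j|\Delta_jg|^2\le(At^{d-1}b)^2.
\]
We apply Lemma \ref{lem:one} with $At^{d-1}b$ in place of $b$, sum over $I$, and
integrate in $y$. As $3A=A_d$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{th:weighted}}

Define $t>0$ by $A_dt^d\eps=2^{-d}\kappa$. We may assume $t\ge1$, because
otherwise the theorem is trivial for a large $C$. Apply Lemma \ref{lem:cover} to
$\Omega=\{f^*>\lambda\}$, with $\eta$ given by
$\eta^{1+\alpha}=e^{-t^2/(2r)}$, and let $Z$ and $U$ be the resulting sets.

Each $\Delta_\bk f$ is a sum of terms of the multiple Haar series of $f$. These
terms are supported on disjoint dyadic rectangles, whose $i$-th side has length
$2^{-\max\{k_i-1,0\}}$. Let $g$ be the sum of all those terms of the Haar series
whose rectangle is contained in $U$. Then
\begin{equation}\label{eq:g}
Sg\le Sf,\qquad\{Sg>0\}\subset U.
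\end{equation}

Take $z\notin Z$ with $f^*(z)>K\lambda$. Then $z\in\Omega$, and we define $\ba$ by
$|I_i(z)|=2^{-a_i}$. We claim that
\begin{equation}\label{eq:corner}
|E_\bk f(z)|\le\lambda\qquad\text{if $k_i<a_i$ for some $i$.}
\end{equation}
If some entry of $\bk$ is $-1$, the left side is zero. Otherwise $E_\bk f(z)$ is
the average of $f$ over a dyadic rectangle which contains a segment through $z$,
in the direction $i$, longer than $I_i(z)$. By maximality this segment contains a
point where $f^*\le\lambda$, and \eqref{eq:corner} follows.

Choose $\bj$ with $|E_\bj f(z)|>K\lambda$. By \eqref{eq:corner}, $\bj\ge\ba$.
Consider the operator
\[
T=\prod_{i=1}^d\big(E^i_{j_i}-E^i_{a_i-1}\big)=\sum_{\ba\le\bk\le\bj}\Delta_\bk.
\]
When the product is expanded, one term is $E_\bj$, and \eqref{eq:corner} applies
to the other $2^d-1$. Hence $|Tf(z)|>\kappa\lambda$. On the other hand, if
$\bk\ge\ba$, the rectangle of the Haar term of $\Delta_\bk f$ at $z$ lies in
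$\widehat R(z)$, and so in $U$. Therefore $Tf(z)=Tg(z)$. Since
$|Tg(z)|\le2^dg^*(z)$, we obtain
\[
g^*(z)>2^{-d}\kappa\lambda=A_dt^d\eps\lambda.
\]
Together with \eqref{eq:g}, this shows that
\[
\{f^*>K\lambda,\ Sf\le\eps\lambda\}\subset
Z\cup\{g^*>A_dt^d\eps\lambda,\ Sg\le\eps\lambda\}.
\]
By Lemmas \ref{lem:cover} and \ref{lem:exp}, the set on the right has measure at
most
\[
\eta\,\mu(\Omega)+Ce^{-t^2/(2r)}\eta^{-\alpha}\mu(\Omega)\le C\eta\,\mu(\Omega).
\]
Finally, $\eta=\exp(-c(\kappa/\eps)^{2/d})$ by the choice of $t$. \qed

\section{Proof of Corollary \ref{cor}}\label{sec:cor}

Take $K=2^d$ and $s\ge1$. Theorem \ref{th:weighted}, with $\eps=2K/s$, gives
\[
\mu(\{K\lambda<f^*\le2K\lambda,\ f^*\ge s\,Sf\})
\le Ce^{-c_1s^{2/d}}\mu(\{f^*>\lambda\})
\]
for some $c_1>0$. We may assume that $f^*\in L^q(\mu)$. Multiplying by
$q\lambda^{q-1}$ and integrating in $\lambda$, we get
\[
K^{-q}(1-2^{-q})\int_{\{f^*\ge s\,Sf\}}(f^*)^q\,d\mu
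\le Ce^{-c_1s^{2/d}}\int(f^*)^q\,d\mu.
\]
This is a tail estimate for $f^*/Sf$ with respect to the measure $(f^*)^q\,d\mu$,
and it yields \eqref{eq:ratio} with $c=c_1/2$.

In \eqref{eq:many} we may assume that the $f_\nu$ are step functions. Let
$F=\max_\nu f_\nu^*$ and $G=\max_\nu Sf_\nu$. Applying Theorem \ref{th:weighted}
to each $f_\nu$, we have
\[
\mu(\{F>K\lambda\})\le CNe^{-c\eps^{-2/d}}\mu(\{F>\lambda\})
+\mu(\{G>\eps\lambda\}).
\]
Choose $\eps=c_q(\log N)^{-d/2}$, with $c_q$ so small that the first coefficient
on the right is at most $K^{-q}/2$. Integrate against $q\lambda^{q-1}\,d\lambda$
and absorb the first term, which is finite, in the left side. This gives
\eqref{eq:many}. \qed

\section{Proofs of Theorem \ref{th:threshold} and Theorem \ref{th:decay}}
\label{sec:negative}

For an integer $m\ge1$, consider the functions of one variable
\[
\phi=\one_{[0,2^{-m})},\qquad
\psi=\frac1m\sum_{j=0}^{m-1}
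\big(\one_{[0,2^{-j-1})}-\one_{[2^{-j-1},2^{-j})}\big).
\]
Both equal $1$ on $[0,2^{-m})$, and $|\psi|\le1$. Therefore $|2\phi-\psi|\le1$.
Also,
\[
(S\phi)^2\le4^{-m}+\sum_{j=1}^m4^{j-1-m}\le1,\qquad S\psi\le m^{-1/2}.
\]
The operator $S$ is subadditive, and the square function of a tensor product is
the product of the square functions of its factors. Let $Q=[0,2^{-m})^d$.

\begin{proof}[Proof of Theorem \ref{th:threshold}]
Let $L$ be a positive integer, put $\lambda=1+2^{d+1-L}$, and define
\[
f=\big(2^d+\tfrac\eps2\big)\phi^{\otimes d}-(2\phi-\psi)^{\otimes d}.
\]
On expanding the second product, the term $2^d\phi^{\otimes d}$ cancels, and all
its other terms contain a factor $\psi$. Hence
\[
Sf\le\tfrac\eps2+3^dm^{-1/2}\le\eps\lambda
\]
everywhere, provided that $m\ge L$ is large enough.

If $x\ge2^{L-m}$, every dyadic interval which contains $x$ and meets $[0,2^{-m})$
has length greater than $2^{L-m}$. So $\phi^*(x)\le2^{-L}$. Outside
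$[0,2^{L-m})^d$ we then have $f^*\le2^{d+1}2^{-L}+1=\lambda$, and consequently
\[
|\{f^*>\lambda\}|\le2^{dL}|Q|.
\]
On $Q$ we have $f=2^d-1+\eps/2$. By \eqref{eq:gamma}, it follows that
\[
\Gamma_d(K,\eps)\ge2^{-dL}\qquad\text{whenever}\qquad
K(1+2^{d+1-L})<2^d-1+\tfrac\eps2.
\]
If $K<2^d-1$, this condition holds for some $L$ depending only on $d$ and $K$. If
$K=2^d-1$, it holds for the least $L$ such that $2^{-L}\le2^{-2d-2}\eps$.
\end{proof}

Since $\Gamma_d(K,\eps)$ is nondecreasing in $\eps$, Theorems \ref{th:weighted}
and \ref{th:threshold} imply Theorem \ref{th:main}.

\begin{proof}[Proof of Theorem \ref{th:decay}]
Take $f=\psi^{\otimes d}$, $\lambda=1/(2K)$ and
$m=\lceil(2K/\eps)^{2/d}\rceil$. Then $Sf\le m^{-d/2}\le\eps\lambda$ everywhere,
and $f=1>K\lambda$ on $Q$. Since $|\{f^*>\lambda\}|\le1$, we conclude that
$\Gamma_d(K,\eps)\ge2^{-md}$.
\end{proof}

\section{Proof of Lemma \ref{lem:cover}}\label{sec:cover}

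We may assume that $\Omega$ is nonempty. Fix $n$ so that $\Omega$ is a union of
dyadic cubes of side $2^{-n}$ and $\omega$ is constant on all such cubes. Every
function below is constant on these cubes, and we treat each cube as a single
point. In this way $\Omega$ becomes a finite set.

The set $U$ will be a level set of a function which has little room to decrease
along a segment. Put $B_0=(2dC_0)^{1/r}$, and let $\mathcal A$ be the class of
functions $v\ge0$ on $[0,1)^d$ such that
\begin{equation}\label{eq:A}
\langle v^r\rangle_\ell^{1/r}\le B_0\min_\ell v
\qquad\text{for every segment }\ell.
\end{equation}
This class is closed under multiplication by positive constants.

\begin{Lem}\label{lem:class}
The class $\mathcal A$ has the following properties.
\begin{enumerate}
\item[a)] There is $w\in\mathcal A$ such that $w\ge1$ on $\Omega$ and
$\int w^{rp}\,d\mu\le2^p\mu(\Omega)$.
\item[b)] If $v\in\mathcal A$, $1\le m\le d$, and $J$ is a dyadic interval, then
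the function
\[
v_{m,J}(x)=\min_{s\in J}v(x_1,\dots,x_{m-1},s,x_{m+1},\dots,x_d)
\]
belongs to $\mathcal A$.
\end{enumerate}
\end{Lem}

\begin{proof}
For a) we use the iteration of Rubio de Francia \cite{RdF}. Let
$M=M_1+\dots+M_d$ and
\[
G=\sum_{k\ge0}(2dC_0)^{-k}M^k\one_\Omega.
\]
Then $G\ge\one_\Omega$ and $M_iG\le2dC_0G$ for each $i$. By \eqref{eq:W1},
$\|G\|_{L^p(\mu)}\le2\mu(\Omega)^{1/p}$. So $w=G^{1/r}$ has the required
properties.

In b), the function $v_{m,J}$ is constant in the direction $m$. Let $\ell$ be a
segment in another direction, and let $\ell_s$ be its translate with $m$-th
coordinate $s\in J$. Then
\[
\langle v_{m,J}^r\rangle_\ell^{1/r}\le\langle v^r\rangle_{\ell_s}^{1/r}
\le B_0\min_{\ell_s}v,
\]
and we take the minimum over $s\in J$.
\end{proof}

We now introduce the random walk. The maximal segments of $\Omega$ in the
direction $i$ form a partition of $\Omega$. Let $\ell_i(z)$ be the one through
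$z$, and let $P_i$ be the conditional expectation on $(\Omega,\mu)$ with respect
to this partition. With $B=C_0B_0$, it follows from \eqref{eq:W2} and \eqref{eq:A}
that
\begin{equation}\label{eq:P}
P_iv(z)\le B\min_{\ell_i(z)}v\le Bv(z),\qquad v\in\mathcal A,\quad z\in\Omega.
\end{equation}
Any product $W$ of the operators $P_i$ is a Markov operator on $\Omega$. We write
$W(z,z')$ for its transition probabilities, and $W(z,F)=W\one_F(z)$. Each $P_i$ is
self-adjoint in $L^2(\Omega,\mu)$, so the adjoint $W^*$ is the product of the same
factors in reverse order, and
\begin{equation}\label{eq:reverse}
\mu(z)W(z,z')=\mu(z')W^*(z',z).
\end{equation}
For $z\in\Omega$ and $0\le m\le d$, put
\[
R_m(z)=I_1(z)\times\dots\times I_m(z)\times\{(z_{m+1},\dots,z_d)\}.
\]

\begin{Lem}\label{lem:walk}
For each $0\le m\le d$ there are a constant $c_m\in(0,1)$, depending only on $m$
and $B$, and a product $W_m$ of $2^m-1$ factors chosen from $P_1,\dots,P_m$, with
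the following property. For every $0<\eta<1$ there is $Z_m(\eta)\subset\Omega$,
with $\mu(Z_m(\eta))\le\eta\,\mu(\Omega)$, such that
\begin{equation}\label{eq:walk}
W_m(z,\{v<1\})\le c_m\eta^{2^m-1}\quad\Longrightarrow\quad
\min_{R_m(z)}v\ge c_m\eta^{2^m-1}
\end{equation}
for all $z\in\Omega\setminus Z_m(\eta)$ and all $v\in\mathcal A$.
\end{Lem}

The exceptional set does not depend on $v$. This is essential, because in the
induction we use a function $v$ that depends on $z$.

\begin{proof}
For $m=0$ we take the identity operator, $c_0=1/2$ and $Z_0(\eta)=\emptyset$.

Let $m\ge1$ and assume the lemma for $m-1$. Put
\[
W=W_{m-1},\qquad N=2^{m-1}-1,\qquad W_m=WW^*P_m,
\]
and
\[
\delta=c_{m-1}(\eta/2)^N,\qquad\gamma=\frac{\eta\delta}4,\qquad
\beta=\frac\gamma{4B^{N+1}},\qquad\delta'=\frac{\beta\delta}2.
\]
Then $\delta'=c_m\eta^{2^m-1}$ for a constant $c_m$ of the required kind, and
$\delta'\le\gamma\delta/8$. Note that the transitions of $W$ and $W^*$ do not
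change the $m$-th coordinate.

\smallskip
\emph{The exceptional set.} For $z,z'\in\Omega$ define
\[
\pi(z,z')=W^*\big(z',\{z''\in\Omega:|I_m(z'')|\ge|I_m(z)|\}\big).
\]
Choose a pair $(z,z')$ at random, with probability $\mu(z)W(z,z')/\mu(\Omega)$. By
\eqref{eq:reverse}, the law of $z$ given $z'$ is $W^*(z',\cdot)$. Thus, given
$z'$, we have $\pi(z,z')=\Phi(Y)$, where $Y=|I_m(z)|$ and
$\Phi(y)=\mathbb P(Y\ge y\mid z')$. The event $\{\Phi(Y)<\gamma\}$ is either empty
or of the form $\{Y\ge y_0\}$ with $\Phi(y_0)<\gamma$. Hence
\[
\mathbb P(\pi(z,z')<\gamma)\le\gamma.
\]
By Chebyshev's inequality, the estimate
\begin{equation}\label{eq:bad1}
W\big(z,\{z':\pi(z,z')<\gamma\}\big)\le\delta/2
\end{equation}
fails only on a set of points $z$ of measure at most
$(2\gamma/\delta)\mu(\Omega)=\eta\,\mu(\Omega)/2$. Let $Z_m(\eta)$ be the union of
this set and $Z_{m-1}(\eta/2)$.

\smallskip
\emph{Proof of \eqref{eq:walk}.} Fix $z\in\Omega\setminus Z_m(\eta)$ and
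$v\in\mathcal A$ with $W_m(z,\{v<1\})\le\delta'$. Let
\[
D=\{z''\in\Omega:P_m(z'',\{v<1\})>1/2\}.
\]
Then $WW^*\one_D(z)\le2\delta'$, and Chebyshev's inequality gives
\begin{equation}\label{eq:bad2}
W\big(z,\{z':W^*(z',D)>\gamma/2\}\big)\le4\delta'/\gamma\le\delta/2.
\end{equation}

Put $J=I_m(z)$ and $u=v_{m,J}$. By Lemma \ref{lem:class}\,b), $u\in\mathcal A$.
Suppose that $z''\in\Omega\setminus D$ has the same $m$-th coordinate as $z$ and
that $|I_m(z'')|\ge|J|$. Since dyadic intervals which meet are nested,
$J\subset I_m(z'')$. So, by \eqref{eq:P},
\begin{equation}\label{eq:u}
u(z'')\ge\min_{\ell_m(z'')}v\ge\frac{P_mv(z'')}B\ge\frac1{2B}.
\end{equation}
Now let $z'$ satisfy $W(z,z')>0$, $\pi(z,z')\ge\gamma$ and
$W^*(z',D)\le\gamma/2$. The points $z''$ to which \eqref{eq:u} applies have
$W^*(z',\cdot)$-measure at least $\gamma/2$. Applying \eqref{eq:P} to $u$, once
for each of the $N$ factors of $W^*$, we get
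\[
u(z')\ge B^{-N}W^*u(z')\ge B^{-N}\,\frac\gamma2\cdot\frac1{2B}=\beta.
\]
In view of \eqref{eq:bad1} and \eqref{eq:bad2}, this shows that
$W(z,\{u/\beta<1\})\le\delta$. As $z\notin Z_{m-1}(\eta/2)$, the induction
hypothesis applies to $u/\beta$ and yields
\[
\min_{R_m(z)}v=\min_{R_{m-1}(z)}u\ge\beta\delta\ge\delta'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
Let $w$ be the function of Lemma \ref{lem:class}\,a), and put $Z=Z_d(\eta)$ and
$\theta=c_d\eta^{2^d-1}$. The walk never leaves $\Omega$, where $w\ge1$, so
$W_d(z,\{w<1\})=0$ for every $z\in\Omega$. By Lemma \ref{lem:walk}, $w\ge\theta$
on $R_d(z)$ for all $z\in\Omega\setminus Z$.

If $w\ge s$ on a segment, then \eqref{eq:A} shows that $w\ge s/(2B_0)$ on its
parent segment. Using this in each of the $d$ directions in turn, we find that
\[
\widehat R(z)\subset U:=\{w\ge(2B_0)^{-d}\theta\},\qquad z\in\Omega\setminus Z.
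\]
Finally, by Chebyshev's inequality and Lemma \ref{lem:class}\,a),
\[
\mu(U)\le\big((2B_0)^d/\theta\big)^{rp}\,2^p\mu(\Omega)
=C\eta^{-\alpha}\mu(\Omega),\qquad\alpha=rp(2^d-1).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} J.~Brossard, Comparaison des ``normes'' $L_p$ du processus croissant
et de la variable maximale pour une martingale r\'eguli\`ere \`a deux indices.
Th\'eor\`eme local correspondant, \emph{Ann. Probab.} \textbf{8} (1980).

\bibitem{BG} D.~L.~Burkholder and R.~F.~Gundy, Extrapolation and interpolation of
quasi-linear operators on martingales, \emph{Acta Math.} \textbf{124} (1970).

\bibitem{CWW} S.-Y.~A.~Chang, J.~M.~Wilson and T.~H.~Wolff, Some weighted norm
inequalities concerning the Schr\"odinger operators, \emph{Comment. Math. Helv.}
\textbf{60} (1985).

\bibitem{Du} J.~Duoandikoetxea, \emph{Fourier Analysis}, Graduate Studies in
Mathematics 29, American Mathematical Society, 2001.

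\bibitem{FGSS} R.~Fefferman, R.~F.~Gundy, M.~Silverstein and E.~M.~Stein,
Inequalities for ratios of functionals of harmonic functions, \emph{Proc. Nat.
Acad. Sci. U.S.A.} \textbf{79} (1982).

\bibitem{FP} R.~Fefferman and J.~Pipher, Multiparameter operators and sharp
weighted inequalities, \emph{Amer. J. Math.} \textbf{119} (1997).

\bibitem{GHS} L.~Grafakos, P.~Honz\'{\i}k and A.~Seeger, On maximal functions for
Mikhlin--H\"ormander multipliers, \emph{Adv. Math.} \textbf{204} (2006).

\bibitem{GS} R.~F.~Gundy and E.~M.~Stein, $H^p$ theory for the poly-disc,
\emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{76} (1979).

\bibitem{Ho} P.~Honz\'{\i}k, Maximal Marcinkiewicz multipliers, \emph{Ark. Mat.}
\textbf{52} (2014).

\bibitem{Jo} J.-L.~Journ\'e, A covering lemma for product spaces, \emph{Proc.
Amer. Math. Soc.} \textbf{96} (1986).

\bibitem{Me} K.~G.~Merryfield, On the area integral, Carleson measures and $H^p$
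in the polydisc, \emph{Indiana Univ. Math. J.} \textbf{34} (1985).

\bibitem{MU} T.~Murai and A.~Uchiyama, Good $\lambda$ inequalities for the area
integral and the nontangential maximal function, \emph{Studia Math.} \textbf{83}
(1986).

\bibitem{Pin} I.~Pinelis, Optimum bounds for the distributions of martingales in
Banach spaces, \emph{Ann. Probab.} \textbf{22} (1994).

\bibitem{Pi1} J.~Pipher, Bounded double square functions, \emph{Ann. Inst. Fourier
(Grenoble)} \textbf{36} (1986).

\bibitem{Pi2} J.~Pipher, A martingale inequality related to exponential square
integrability, \emph{Proc. Amer. Math. Soc.} \textbf{118} (1993).

\bibitem{RdF} J.~L.~Rubio de Francia, Factorization theory and $A_p$ weights,
\emph{Amer. J. Math.} \textbf{106} (1984).

\end{thebibliography}

\end{document}
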